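# Horseshoes for holomorphic germs tangent to the identity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We shall prove that a generic germ of biholomorphism of $(\mathbb C^2,O)$ tangent to the identity, of any order, has horseshoes in every neighbourhood of the origin, and saddle cycles of all sufficiently large periods accumulating at the origin. In particular, it is not topologically conjugated to the time-1 map of any flow. This disproves the conjectured extension of Camacho's theorem to several variables. The same conclusions hold for every automorphism of $\mathbb C^2$ whose leading term satisfies an explicit open and dense condition.

## 0. Introduction

In one complex variable the dynamics of a germ tangent to the identity is completely understood. Let $f(z)=z+az^{\nu+1}+O_{\nu+2}$ with $a\ne0$, where $O_k$ denotes a remainder of order at least $k$. By the Leau-Fatou flower theorem, every point close to the origin converges to it under $f$ or under $f^{-1}$. Moreover, Camacho [C] and Shcherbakov [S] proved that $f$ is locally topologically conjugated to the time-1 map of $z^{\nu+1}\partial/\partial z$.

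In several variables a germ tangent to the identity has the form
$$F=I+P+O_{\nu+2},\tag{0.1}$$
where $P\not\equiv O$ is homogeneous of degree $\nu+1\ge2$. The formal classification has been studied by Écalle [É] and, through renormalized Poincaré-Dulac normal forms, by Abate and Raissy [AR]. On the dynamical side, Écalle [É], Hakim [H], Abate [A1] and many others have constructed parabolic curves and domains; see [L] for a recent survey. These sets usually fill only part of a neighbourhood of the origin, and describing a full neighbourhood is a central problem of the subject (see [A2, AT]). The expected answer was the following.

**Conjecture** (see [AT, Introduction]): *In any dimension, a generic germ tangent to the identity is locally topologically conjugated to the time-1 map of a homogeneous vector field.*

This conjecture motivated the study of real trajectories of homogeneous vector fields by means of meromorphic connections, begun by Abate and Tovena [AT]. Complicated behaviour has been found in special families. There are time-1 maps with (necessarily non-isolated) periodic points accumulating at the origin [AT]. Astorg and Boc Thaler [AB] found wandering domains, and topological invariants not determined by any finite jet, for skew-products with two purely imaginary directors; see also [B]. As far as we know, the generic case has remained open.

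We shall show that in dimension two the conjecture fails for generic germs of every order. Put $\kappa=1/\nu$. Recall that $[e]\in\mathbb P^1$ is a *characteristic direction* of $P$ if $P(e)=\lambda e$, and that it is *non-degenerate* if $\lambda\ne0$. In this case we can rescale $e$ so that $P(e)=-\kappa e$; we then call $e$ an *attracting vector*. By Euler's identity, $e$ is an eigenvector of $dP_e+\kappa I$ with eigenvalue $-1$. The other eigenvalue $\gamma$ will be called the *exponent* of $[e]$; up to a negative factor, it is Hakim's director.

**Definition 0.1:** A homogeneous map $P\colon\mathbb C^2\to\mathbb C^2$ of degree $\nu+1$ is *admissible* if it has exactly $\nu+2$ distinct characteristic directions, all non-degenerate, and all their exponents have non-zero real part.

Admissible maps form an open dense set of full measure. For instance, the generic family in the list of quadratic terms used in [AR] is
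$$P(z,w)=\bigl(-\rho z^2+(1-\tau)zw,\ (1-\rho)zw-\tau w^2\bigr).$$
Its exponents are $1/\rho$, $1/\tau$ and $1/(1-\rho-\tau)$, so it is admissible when $\rho$, $\tau$ and $1-\rho-\tau$ have non-zero real part.

We denote by $B_r$ the ball of radius $r$ centered at the origin $O$.

**Definition 0.2:** A germ $F$ of $(\mathbb C^2,O)$ of the form (0.1) is *chaotic* if there is $C>0$ such that:

1. for every sufficiently large integer $p$, the germ $F$ has a saddle cycle of exact period $p$ contained in the ball of radius $C(\log p)^{-1/\nu}$;
2. for every sufficiently small $r$ there are an integer $p\le\exp(Cr^{-\nu})$ and a compact hyperbolic set $\Lambda=F^p(\Lambda)$, whose $F$-orbit lies in $B_r$, such that $F^p|_\Lambda$ is topologically conjugated to the full shift on two symbols;
3. there are orbits converging to $O$ both in the future and in the past without being tangent to any direction.

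In particular, a chaotic germ has positive topological entropy in every neighbourhood of the origin.

Given a polynomial map $J=I+P+O_{\nu+2}$ of degree at most $k$, with $k\ge\nu+1$, let $\mathcal B_r^k(J)$ be the affine Banach space of bounded holomorphic maps $B_r\to\mathbb C^2$ with $k$-jet $J$ at $O$. Our main result is the following.

**Theorem 0.1:** *Let $P$ be admissible, of degree $\nu+1\ge2$. Then:*

*(i) for all $r$, $k$ and $J$ as above, the chaotic germs contain an open dense subset of $\mathcal B^k_r(J)$ and, for every large $d$, almost every polynomial map in $\mathcal B^k_r(J)$ of degree at most $d$;*

*(ii) every holomorphic automorphism of $\mathbb C^2$ of the form (0.1) is chaotic;*

*(iii) if $\nu=1$, every germ of the form (0.1) either has a smooth invariant holomorphic curve through the origin or is chaotic.*

**Corollary 0.2:** *A chaotic germ is not locally topologically conjugated to the time-1 map of any continuous local flow. Hence the Conjecture is false in dimension two, in every order. Furthermore, no germ with admissible leading term is topologically determined by a finite jet.*

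Part (ii) gives explicit examples.

**Corollary 0.3:** *Let $F$ be an automorphism of $\mathbb C^2$ of the form (0.1) with constant Jacobian, so that $P=(H_w,-H_z)$ for a homogeneous polynomial $H$. If $H$ has no multiple factors then $F$ is chaotic. For instance, for every $\nu\ge1$ the following map is chaotic:*
$$F(z,w)=\bigl(z+w^{\nu+1},\ w+(z+w^{\nu+1})^{\nu+1}\bigr).$$

Let us describe the mechanism. In Section 1 we shall show that the vector field $P$ has a real trajectory arriving from infinity along a characteristic line, and going back to infinity along a characteristic line, in finite time. A small rescaled copy of it guides orbits of $F$ from an attracting parabolic curve to a repelling one, and a second copy leads back. For the time-1 map of $P$, adjacent attracting and repelling curves are pieces of the same line. For $F$ they are in general split by an exponentially small amount, studied in Section 2. In Section 3 we shall use the splitting to join consecutive passages of very general lengths into true orbits. A passage of length $N$ comes as close as $N^{-\kappa}$ to the origin, while the junctions occur at distance about $(\log N)^{-\kappa}$. In Section 4 we shall prove that automorphisms are always split, and deduce that splitting is generic.

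Several ingredients have classical antecedents. The splitting of parabolic curves is an instance of the Stokes phenomenon behind Écalle's analytic invariants [É]; for a degenerate fixed point of the Hénon map it was studied in [GS]. Long passages near a parabolic point are the subject of Lavaurs-type theorems such as those of [AB, B]. The coding in Section 3 is modelled on the methods of Shilnikov [Sh] and Moser [M]. Proposition 4.1 adapts an argument of Ushiki [U] for saddle points. Finally, Proposition 1.3 is close to the theory of Delaunay decompositions of affine surfaces, due to Veech and extended in [BCT]; we shall give a direct proof.

## 1. Saddle connections

In this section $P$ is admissible, and $\Sigma\subset\mathbb P^1$ is its set of characteristic directions. A *solution* is a solution of $z'=P(z)$, in real or complex time. We shall use three elementary facts.

First, if $z(s)$ is a solution then so is $\lambda z(\lambda^\nu s+b)$. Consequently there is $a_0>0$ such that every non-zero solution defined at $s_0$ is holomorphic in the disk
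$$|s-s_0|<a_0\|z(s_0)\|^{-\nu}.\tag{1.1}$$
Second, the spherical derivative of the direction $[z(s)]$ of a solution is
$$[z]^{\#}=\|z\|^\nu\chi([z]),\qquad\text{where}\quad\chi([z])=\frac{|\det(z,P(z))|}{\|z\|^{\nu+2}}.\tag{1.2}$$
The function $\chi$ is continuous on $\mathbb P^1$ and positive outside $\Sigma$. Third, $z(s)$ is a solution if and only if $\vartheta\mapsto\exp(\kappa\vartheta)\,z(\exp\vartheta)$ is an integral curve of
$$Y=P+\kappa I.$$
An attracting vector is a zero of $Y$, with eigenvalues $-1$ and $\gamma$.

**Lemma 1.1:** *The reciprocals of the exponents of $P$ add up to $\nu$. In particular, some exponent has positive real part.*

*Proof:* Choose coordinates so that $[0:1]\notin\Sigma$, and put $Q(y)=P_2(1,y)-yP_1(1,y)$. The exponent of $[1:y_0]\in\Sigma$ is $-\kappa Q'(y_0)/P_1(1,y_0)$. So the form $-\nu P_1(1,y)\,dy/Q(y)$ has residue $1/\gamma$ at a direction of exponent $\gamma$, and residue $-\nu$ at infinity. The residue theorem concludes the proof. ∎

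**Lemma 1.2:** *Let $e$ be an attracting vector with $\operatorname{Re}\gamma>0$. There is a holomorphic germ $E\colon(\mathbb C,0)\to(\mathbb C^2,e)$, with $E'(0)$ independent of $e$, such that $s^{-\kappa}E(qs^\gamma)$ is a solution for every $q$. For $y\ne0$ in the disk of convergence, $E(y)$ lies on no characteristic line.*

*Proof:* The point $e$ is a saddle for the real flow of $Y$. Its unstable manifold is a smooth complex curve, transverse to $\mathbb Ce$ because $\gamma\ne-1$. Linearizing $Y$ on this curve we get a parametrization $E$ with $\gamma yE'(y)=Y(E(y))$, which gives the first assertion. The characteristic lines are $Y$-invariant. If one of them contained $E(y)$ for some $y\ne0$, it would contain the whole image of $E$, and this is impossible. ∎

We are free to replace $E(y)$ by $E(ay)$ with $a\neq0$. Put $\omega_0=\exp(-i\pi\kappa)$ and $\omega_1=\omega_0^{-1}$, so that $\omega_j^\nu=-1$.

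**Proposition 1.3:** *There are attracting vectors $e_0$, $e_1$ (possibly on the same line) whose exponents $\gamma_0$, $\gamma_1$ have positive real part, parametrizations $E_0$, $E_1$ as in Lemma 1.2, and solutions $c_0,c_1\colon(0,1)\to\mathbb C^2$ avoiding the characteristic lines, such that for $j=0,1$*
$$c_{1-j}(s)=\omega_jc_j(1-s),\qquad\text{and}\qquad c_j(s)=s^{-\kappa}E_j(s^{\gamma_j})\ \text{ for small }s.$$

*Proof:* Choose $e_0$ by Lemma 1.1 and $E_0$ by Lemma 1.2. If $E_0$ were entire, $\vartheta\mapsto[E_0(\exp\vartheta)]$ would be a non-constant map $\mathbb C\to\mathbb P^1$ omitting $\nu+2\ge3$ points, against Picard's theorem. So we can rescale $y$ in such a way that $E_0$ has radius of convergence $1$ and does not extend holomorphically to $y=1$. Put
$$c_0(s)=s^{-\kappa}E_0(s^{\gamma_0}),\qquad c_1(s)=\omega_0c_0(1-s).$$
Both are solutions on $(0,1)$, and $\|c_1(s)\|\to\infty$ as $s\to1$. Since $\operatorname{Re}\gamma_0>0$, the solution $c_1$ is also holomorphic, and avoids the characteristic lines, in a sector $\{|\arg s|<\delta,\ |s|<\delta\}$. It does not extend to $s=0$, and thus (1.1) gives
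$$s\|c_1(s)\|^\nu\ge a_0\quad\text{for small }s>0.\tag{1.3}$$

We claim that $[c_1(s)]$ has no limit point outside $\Sigma$ as $s\downarrow0$. Suppose that $s_n\downarrow0$ and $[c_1(s_n)]\to\zeta\notin\Sigma$. The solutions $u_n(s)=s_n^\kappa c_1(s_ns)$ are defined on sectors exhausting $W=\{|\arg s|<\delta\}$, and the maps $[u_n]$ omit $\Sigma$. By Montel's theorem we may assume that $[u_n]$ converges locally uniformly on $W$. The limit takes the value $\zeta$ at $1$, so it omits $\Sigma$ by Hurwitz's theorem. Then (1.2) shows that the $u_n$ are locally uniformly bounded. Hence we may assume that they converge to a solution $G$ defined on all of $W$. By (1.3), $G(1)\ne O$, and $[G(1)]=\zeta$.

As $\zeta\notin\Sigma$, the map $(\lambda,b)\mapsto\lambda G(b)$ is a local biholomorphism at $(1,1)$. So $u_n(1)=\lambda_nG(b_n)$ with $(\lambda_n,b_n)\to(1,1)$. By uniqueness of solutions,
$$u_n(s)=\lambda_nG\bigl(b_n+\lambda_n^\nu(s-1)\bigr).$$
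For large $n$ the half-line $b_n+\lambda_n^\nu[0,+\infty)$ lies in $W$, so the right-hand side is defined for all real $s\ge1$. But $u_n(s)$ tends to infinity as $s\uparrow1/s_n$. This contradiction proves the claim.

The limit set of $[c_1(s)]$ is connected, so $[c_1(s)]$ tends to a point $[e_1]\in\Sigma$. Take $e_1$ attracting, choose linear coordinates with $e_1=(1,0)$, and write $c_1=(x,xy)$. As $s\downarrow0$ we have
$$y\to0,\qquad x^{-\nu}\to0,\qquad(x^{-\nu})'=-\nu P_1(1,y)\to1.$$
Thus $sx^\nu\to1$. After multiplying $e_1$ by a $\nu$-th root of unity, we get $s^\kappa c_1(s)\to e_1$. This means that a non-constant real trajectory of $Y$ tends to $e_1$ in negative time. Since $e_1$ is a hyperbolic zero of $Y$, we must have $\operatorname{Re}\gamma_1>0$, and the trajectory lies in the unstable manifold. So $c_1(s)=s^{-\kappa}E_1(as^{\gamma_1})$ for small $s$ and some $a\ne0$, and it remains to rescale $y$. ∎

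We fix these data once and for all. For $q$ close to $1$, let $\Gamma_j(q,s)$ be the solution equal to $s^{-\kappa}E_j(qs^{\gamma_j})$ for small $s>0$. It is defined for $0<s\le2/3$, depends holomorphically on $q$, and avoids the characteristic lines.

**Lemma 1.4:** *For $j=0,1$ the map*
$$\Psi_j(q^+,q^-)=\Gamma_j(q^+,\tfrac12)-\omega_{1-j}\Gamma_{1-j}(q^-,\tfrac12)$$
*vanishes at $(1,1)$ and is a local biholomorphism there.*

*Proof:* For $\lambda$ close to $1$ we have $\Gamma_j(\lambda^{\gamma_j},s)=\lambda^\kappa c_j(\lambda s)$. So the two terms of $\Psi_j$ are reparametrizations of the curves $\lambda^\kappa c_j(\lambda/2)$ and $\lambda^\kappa c_j(1-\lambda/2)$. At $\lambda=1$ both pass through $c=c_j(1/2)$, with tangent vectors $\kappa c\pm\frac12P(c)$. These are independent because $[c]\notin\Sigma$. ∎

We fix a disk $\Delta=\{|q-1|<\rho\}$, with $\rho<1/4$, so small that the $\Gamma_j$ are defined for $q$ near $\overline\Delta$ and the $\Psi_j$ are biholomorphisms near $\overline\Delta{}^2$.

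## 2. Splitting of parabolic curves

In this section $F$ is a germ of the form (0.1), $e$ is an attracting vector with $\operatorname{Re}\gamma>0$, and $E$ is given by Lemma 1.2. From now on $C$ denotes positive constants depending only on $F$ and on the data already fixed, and $a\asymp b$ means $C^{-1}b\le a\le Cb$.

Choose $\varepsilon>0$ so that $(x,y)\mapsto xE(y)$ is an embedding of $\mathbb C^*\times\{|y|<4\varepsilon\}$. We shall use the coordinates $(t,y)$ defined by
$$z=t^{-\kappa}E(y),$$
where $t$ varies on the Riemann surface of the logarithm. By Lemma 1.2, in these coordinates $P=\partial_t+(\gamma y/t)\partial_y$. Since $t$ and $y$ are homogeneous of degrees $-\nu$ and $0$, Taylor's formula shows that for $|y|<3\varepsilon$ and $|t|$ large $F(t,y)=(t_1,y_1)$, where
$$t_1=t+1+A(t,y),\qquad y_1=(t_1/t)^\gamma y+B(t,y),\tag{2.1}$$
with $A=O(|t|^{-\kappa})$ and $B=O(|t|^{-1-\kappa})$. The same bounds hold for $\partial_yA$ and $\partial_yB$ when $|y|\le2\varepsilon$.

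For $\pi/2<\theta\le3\pi/4$ put $S(\theta,R)=\{t:|\arg(t-R)|<\theta\}$. On this sector $|t|\ge R/2$. If $t_0\in S(\theta,R)$ and $|t_{n+1}-t_n-1|\le1/10$ for all $n$, then
$$t_n\in S(\theta,R),\qquad|t_n|\ge\tfrac14(|t_0|+n),\qquad\sum_{n\geq0}|t_n|^{-1-\kappa}\le C|t_0|^{-\kappa}.\tag{2.2}$$

The next lemma is a version of the Écalle-Hakim theorem on a large sector.

**Lemma 2.1:** *If $R$ is large, for each $t\in S(3\pi/4,R)$ there is a unique $y=h(t)$ such that the forward orbit of $(t,y)$ stays in $\{|y|\le\varepsilon\}$. The function $h$ is holomorphic, $h(t)=O(|t|^{-\kappa})$, and the graph of $h$ is forward invariant.*

*Proof:* Fix $t_0$. Let $\mathcal U\subset\ell^\infty$ be the polydisk of sequences $(a_n,y_n)_{n\ge0}$ with $\sup|a_n|<1/10$ and $\sup|y_n|<2\varepsilon$. Put $t_n=t_0+n+a_0+\dots+a_{n-1}$, and define
$$\mathcal T(a,y)_n=\Bigl(A(t_n,y_n),\ -\sum_{l\ge n}(t_n/t_{l+1})^\gamma B(t_l,y_l)\Bigr).$$
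By (2.2) and $\operatorname{Re}\gamma>0$, the factors $(t_n/t_{l+1})^\gamma$ are uniformly bounded. So $\mathcal T$ is holomorphic on $\mathcal U$, with norm at most $C|t_0|^{-\kappa}$. By Cauchy's estimates, for large $R$ it is a contraction of the closed polydisk with half the radii. Its fixed point depends holomorphically on $t_0$, being a uniform limit of iterates.

The second equation in (2.1) can be written as
$$y_{n+1}t_{n+1}^{-\gamma}=y_nt_n^{-\gamma}+B(t_n,y_n)t_{n+1}^{-\gamma},$$
and $y_nt_n^{-\gamma}\to0$ whenever $y_n$ is bounded. Hence the fixed points of $\mathcal T$ in the smaller polydisk are exactly the orbits staying in $\{|y|\le\varepsilon\}$. All the assertions follow. ∎

Put $S=S(2\pi/3,R_1)$, with $R_1\ge2R$ large. On the graph of $h$ the germ acts by $f(t)=t+1+A(t,h(t))$. Cauchy's estimates show that on $S$ both $h'$ and $f'-1$ are $O(|t|^{-1-\kappa})$.

There is a Fatou coordinate on $S$. Indeed, let $\varphi$ be a primitive of $\prod_{n\ge0}f'\circ f^n$. By (2.2), $\varphi'=1+O(|t|^{-\kappa})$. Moreover $\varphi\circ f-\varphi$ is constant, and letting $t\to\infty$ we find
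$$\varphi\circ f=\varphi+1.$$
For large $R_1$ the map $\varphi$ is injective, $\varphi(t)/t\to1$ at infinity, and $\varphi(S)$ contains a set $\{|\tau|>R_2,\ |\arg\tau|<5\pi/8\}$.

**Lemma 2.2:** *For $t\in S$ and $|y|\le\varepsilon$ put $v(t,y)=t^{-\gamma}\bigl(y-h(t)\bigr)$. Then $v\circ F=bv$, where $b$ is holomorphic and $b=1+O(|t|^{-1-\kappa})$.*

*Proof:* The function $y\mapsto y_1-h(t_1)$ vanishes at $y=h(t)$. By (2.1) its derivative is $1+\gamma/t+O(|t|^{-1-\kappa})$. On the other hand, $(t/t_1)^\gamma=1-\gamma/t+O(|t|^{-1-\kappa})$. ∎

We now reverse time. Choose a sign $\sigma=\pm1$, and put $\omega=\exp(-i\pi\sigma\kappa)$. Multiplication by $\omega$ is the map $(t,y)\mapsto(e^{i\pi\sigma}t,y)$. Since $\omega^\nu=-1$, the germ
$$F^*(z)=\omega^{-1}F^{-1}(\omega z)$$
is again of the form $I+P+O_{\nu+2}$. Let $h^*$ and $v^*$ be the corresponding functions, and put
$$h^+=h,\qquad v^+=v,\qquad h^-(t)=h^*(e^{-i\pi\sigma}t),\qquad v^-(z)=v^*(\omega^{-1}z).$$
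The graph of $h^-$ is a repelling parabolic curve of $F$. Both $h^+$ and $h^-$ are defined on $V=S\cap e^{i\pi\sigma}S$, a convex sector of opening $\pi/3$ around a half-line in $i\sigma\mathbb R^+$. For $t\in V$ and $|y|\le\varepsilon$ we have the exact identity
$$v^+-e^{-i\pi\sigma\gamma}v^-=D(t),\qquad\text{where}\quad D(t)=t^{-\gamma}\bigl(h^-(t)-h^+(t)\bigr).\tag{2.3}$$

**Definition 2.1:** The germ $F$ *splits at* $(e,\sigma)$ if $D\not\equiv0$ on $V$.

By the uniqueness in Lemma 2.1, this does not depend on the choice of $\varepsilon$, $R$ and $R_1$. A non-zero splitting takes all small non-zero values, in a controlled way:

**Proposition 2.3:** *Assume that $F$ splits at $(e,\sigma)$. Then for every sufficiently small $d\in\mathbb C^*$ there is a holomorphic map $\Theta_d\colon\{|w-d|<|d|/2\}\to V$ such that*
$$D\bigl(\Theta_d(w)\bigr)=w\qquad\text{and}\qquad|\Theta_d(w)|\asymp\log(1/|d|).$$

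*Proof:* We take $\sigma=1$, the other case being symmetric. We regard $D$ as a function of $\tau=\varphi(t)$ on a half-strip $\{|\operatorname{Re}\tau|<4,\ \operatorname{Im}\tau\ge R_3\}$. By (2.3), $D$ is a constant multiple of the restriction of $v^-$ to the graph of $h^+$. So Lemma 2.2, applied to $F^*$, yields
$$D(\tau+1)=e^{\beta(\tau)}D(\tau),$$
with $\beta$ holomorphic and $\beta(\tau)=O(|\tau|^{-1-\kappa})$. For $0<\operatorname{Re}\tau<1$ set
$$g(\tau)=\int_{iR_3}^{i\infty}\frac{\beta(s)\,ds}{1-e^{2\pi i(s-\tau)}}.$$
Moving the unbounded part of the path to $\operatorname{Re}s=-1/2$ or to $\operatorname{Re}s=1/2$, we extend $g$ to the region where $-1/4\le\operatorname{Re}\tau\le5/4$ and $\operatorname{Im}\tau$ is large. The residue theorem gives $g(\tau+1)=g(\tau)-\beta(\tau)$. By dominated convergence, $g(\tau)\to0$ uniformly as $\operatorname{Im}\tau\to+\infty$.

Thus $De^g$ is $1$-periodic, and so it is a holomorphic function of $e^{2\pi i\tau}$ on a punctured disk. This function is not identically zero, and it tends to $0$ at the puncture because $D(t)=O(|t|^{-\kappa-\operatorname{Re}\gamma})$. Hence there are an integer $m\ge1$ and $c\ne0$ such that
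$$D(\tau)=c\,e^{2\pi im\tau}\bigl(1+o(1)\bigr)\quad\text{as }\operatorname{Im}\tau\to+\infty.$$
By the functional equation for $D$, this holds uniformly for $|\operatorname{Re}\tau|\le3$.

Choose $\tau_d$ with $ce^{2\pi im\tau_d}=d$ and $|\operatorname{Re}\tau_d|\le1/2$. As $d\to0$, the functions $\zeta\mapsto D(\tau_d+\zeta)/d$ converge to $e^{2\pi im\zeta}$ uniformly on $\{|\zeta|\le2\}$. The limit has a holomorphic right inverse on $\{|w-1|<3/4\}$ with values in the unit disk. By Rouché's theorem, for small $d$ the approximating functions have one on $\{|w-1|<1/2\}$. Since $|\tau_d|\asymp\log(1/|d|)$ and $\varphi(t)/t\to1$, we are done. ∎

## 3. Horseshoes

In this section we shall apply the previous constructions at the two ends $e_0$ and $e_1$ of the saddle connection given by Proposition 1.3.

**Definition 3.1:** A germ $F$ of the form (0.1), with $P$ admissible, is *split* if for $j=0,1$ it splits at $(e_j,\sigma_j)$ for a sign $\sigma_j$ such that $\exp(-i\pi\sigma_j\kappa)=\omega_j$.

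When $\nu\ge2$ this means $\sigma_0=1$ and $\sigma_1=-1$. When $\nu=1$ all signs are allowed.

We first show that orbits starting close to an attracting parabolic curve follow the saddle connection. The index $j$ is omitted in the next statement, which does not require $F$ to be split.

**Lemma 3.1:** *For every $\eta>0$ there is $T>0$ with the following property. Let $q\in\Delta$, let $t_0\in S$ with $|t_0|\ge T$, and let $N\ge T|t_0|$. Let $z$ be the point with coordinates $t_0$ and $y_0=h(t_0)+qN^{-\gamma}t_0^\gamma$. If $n_*$ is an integer with $|n_*-N/2|\le1$, then*
$$\bigl\|N^\kappa F^{n_*}(z)-\Gamma(q,\tfrac12)\bigr\|<\eta,$$
*and $\|F^n(z)\|\asymp(|t_0|+n)^{-\kappa}$ for $0\le n\le n_*$.*

*Proof:* All limits are taken as $T\to\infty$ and are uniform in the data. Fix a small $s_0\in(0,1/3)$, and write $F^n(z)=(t_n,y_n)$. Assume that $n\le s_0N$ and that $|y_l|\le\varepsilon$ for $l<n$. Then (2.1), (2.2) and Lemma 2.2 give
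$$t_n=t_0+n+O\bigl(n|t_0|^{-\kappa}\bigr),\qquad y_n=h(t_n)+q\,(t_n/N)^\gamma\bigl(1+O(|t_0|^{-\kappa})\bigr).$$
For large $T$ we have $|t_n|\le2s_0N$, and so $|y_n|\le o(1)+Cs_0^{\operatorname{Re}\gamma}$. This is less than $\varepsilon$ if $s_0$ has been chosen small enough, independently of $T$. By induction the formulas hold up to $n_0=\lfloor s_0N\rfloor$. They give the norm estimate for $n\le n_0$, and
$$N^\kappa F^{n_0}(z)-s_0^{-\kappa}E(qs_0^\gamma)\to O.$$

Now, uniformly on compact sets,
$$N^\kappa F(N^{-\kappa}u)=u+\frac1NP(u)+O(N^{-1-\kappa}).$$
So the rescaled map is a consistent Euler scheme of step $1/N$ for $P$. The discrete Gronwall inequality then yields
$$N^\kappa F^n(z)-\Gamma(q,n/N)\to O$$
uniformly for $n_0\le n\le n_*$. Since $\Gamma(q,s)$ is bounded and bounded away from $O$ on $\overline\Delta\times[s_0/2,2/3]$, both assertions follow. ∎

Given positive integers $L$ and $N_*$, an *itinerary* is a sequence $(N_k)_{k\in\mathbb Z}$ of integers $N_k\ge N_*$ such that, of any two consecutive terms, one is at least $L$ times the other. We put $M_k=\min\{N_{k-1},N_k\}$. The main technical result of the paper is the following.

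**Theorem 3.2:** *Let $F$ be split. If $L$ and $N_*$ are suitably chosen, to every itinerary one can associate points $z_k$ with $F^{N_k}(z_k)=z_{k+1}$ in such a way that:*

*(a) $\|z_k\|\asymp(\log M_k)^{-\kappa}$, and for $0\le n\le N_k$*
$$\|F^n(z_k)\|\le C\bigl(\min\{n+\log M_k,\ N_k-n+\log M_{k+1}\}\bigr)^{-\kappa};$$

*(b) the distance of $[z_k]$ from $\Sigma$ tends to $0$ as $M_k\to\infty$, whereas the directions of the points $F^{\lfloor N_k/2\rfloor}(z_k)$ stay in a fixed compact subset of $\mathbb P^1\setminus\Sigma$;*

*(c) the tangent space at $z_k$ has linear coordinates $(\xi^+,\xi^-)$ such that $dF^{N_k}$ sends the cone $|\xi^-|\le|\xi^+|$ into the cone $|\xi^-|\le|\xi^+|/4$, multiplying $|\xi^+|$ at least by $4$; the same holds for the inverse, with $\xi^+$ and $\xi^-$ exchanged;*

*(d) shifting the itinerary by two places shifts the points $z_k$ and these coordinates by two places. On the itineraries with values in a given finite set, they depend continuously on the itinerary in the product topology.*

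*Proof:* We first build a chart at each junction, and then match consecutive charts.

Fix $k$, let $j\in\{0,1\}$ be its parity, and work at $(e_j,\sigma_j)$, writing $\gamma=\gamma_j$ and $\sigma=\sigma_j$. For $(q^+,q^-)\in\Delta^2$ put
$$w_k(q^+,q^-)=q^+N_k^{-\gamma}-q^-e^{-i\pi\sigma\gamma}N_{k-1}^{-\gamma},\qquad d_k=w_k(1,1).$$
Since $\operatorname{Re}\gamma_j>0$, we can fix $L$ so large that for all itineraries
$$|d_k|\ge\tfrac12\Bigl(\bigl|N_k^{-\gamma}\bigr|+\bigl|e^{-i\pi\sigma\gamma}N_{k-1}^{-\gamma}\bigr|\Bigr).\tag{3.1}$$
Then $|d_k|\asymp M_k^{-\operatorname{Re}\gamma}$, and $|w_k-d_k|<|d_k|/2$ because $\rho<1/4$. If $N_*$ is large, Proposition 2.3 allows us to define $Z_k(q^+,q^-)\in\mathbb C^2$ as the point with coordinates
$$t=\Theta_{d_k}\bigl(w_k(q^+,q^-)\bigr),\qquad y=h^+(t)+q^+N_k^{-\gamma}t^\gamma.$$
We have
$$|t|\asymp\log M_k,\tag{3.2}$$
and so $y\to0$ as $M_k\to\infty$. By (2.3),
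$$v^+\circ Z_k=q^+N_k^{-\gamma},\qquad v^-\circ Z_k=q^-N_{k-1}^{-\gamma}.\tag{3.3}$$
In particular $Z_k$ is a biholomorphism of $\Delta^2$ onto its image. It depends only on $j$, $N_{k-1}$ and $N_k$.

By (3.2), as $N_*\to\infty$ the quantities $|t|$, $N_k/|t|$ and $N_{k-1}/|t|$ tend to infinity uniformly. By (3.3) we can therefore apply Lemma 3.1 to $F$ at the point $Z_k$, and to $F^*$ at the point $\omega_j^{-1}Z_k$. Using the second application at the index $k+1$, we obtain
$$N_k^\kappa F^{\lfloor N_k/2\rfloor}\bigl(Z_k(q_k^+,q_k^-)\bigr)=\Gamma_j(q_k^+,\tfrac12)+o(1),$$
$$N_k^\kappa F^{-\lceil N_k/2\rceil}\bigl(Z_{k+1}(q_{k+1}^+,q_{k+1}^-)\bigr)=\omega_{1-j}\Gamma_{1-j}(q_{k+1}^-,\tfrac12)+o(1).$$
The errors are holomorphic on $\Delta^2$, and tend to zero as $N_*\to\infty$ uniformly in $k$ and in the itinerary.

The equation $F^{N_k}\bigl(Z_k(q_k^+,q_k^-)\bigr)=Z_{k+1}(q_{k+1}^+,q_{k+1}^-)$ says that the two left-hand sides agree. So it has the form $\Psi_j(q_k^+,q_{k+1}^-)=o(1)$. By Lemma 1.4 it is equivalent to
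$$(q_k^+,q_{k+1}^-)=\mathcal T_k(q_k^+,q_k^-,q_{k+1}^+,q_{k+1}^-),\tag{3.4}$$
where $\mathcal T_k$ is holomorphic on $\Delta^4$ and uniformly close to the constant $(1,1)$.

Let $\Delta'=\{|q-1|\le\rho/2\}$. By Cauchy's estimates, for large $N_*$ each $\mathcal T_k$ maps $(\Delta')^4$ into $(\Delta')^2$, with Lipschitz constant at most $1/4$ in the maximum norm. Each unknown $q_k^\pm$ occurs exactly once on the left-hand side of the system (3.4). Hence the system is the fixed point equation of a contraction of $\bigl((\Delta')^2\bigr)^{\mathbb Z}$, endowed with the supremum distance. We take its unique solution and put $z_k=Z_k(q_k^+,q_k^-)$.

Properties (a) and (b) follow from (3.2) and Lemma 3.1.

For (c), use the coordinates induced by $dZ_k$. Differentiating (3.4), we see that a tangent vector $\xi_k$ and its image $\xi_{k+1}$ satisfy
$$\max\{|\xi_k^+|,|\xi_{k+1}^-|\}\le\tfrac14\max\{|\xi_k^+|,|\xi_k^-|,|\xi_{k+1}^+|,|\xi_{k+1}^-|\},$$
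and therefore
$$\max\{|\xi_k^+|,|\xi_{k+1}^-|\}\le\tfrac14\max\{|\xi_k^-|,|\xi_{k+1}^+|\}.$$
If $\xi_k\neq0$ and $|\xi_k^-|\le|\xi_k^+|$, the last maximum must be $|\xi_{k+1}^+|$. This gives the first half of (c), and the second half is symmetric.

The first assertion in (d) follows from uniqueness. Finally, take two itineraries, and let $\delta_k\le\rho$ be the distance between the corresponding pairs $(q_k^+,q_k^-)$. If the itineraries agree at the places $k-2,\dots,k+1$, then (3.4) gives
$$\delta_k\le\tfrac14\max\{\delta_{k-1},\delta_k,\delta_{k+1}\}.$$
So if they agree for $|k|\le n+1$ we get $\delta_0\le4^{-n}\rho$. This proves continuity. ∎

**Remark 3.1:** For generic $P$ one can take $L=1$, so that every sequence of large integers is realized. Indeed, $d_k=0$ forces $\operatorname{Re}(1/\gamma_j)\in\{1/2,1/4,1/6,\dots\}$. If these values are excluded, (3.1) holds for all ratios $N_k/N_{k-1}$ with a smaller positive constant, and it suffices to shrink $\rho$.

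**Corollary 3.3:** *Every split germ is chaotic.*

*Proof:* We check the three conditions in Definition 0.2.

(1) Given a large $p$, put $N=\lfloor p/(L+3)\rfloor\le p/4$, and take $N_{2k}=N$ and $N_{2k+1}=p-N$. By (d) we have $F^p(z_0)=z_0$. By (a) the cycle lies in a ball of radius $C(\log p)^{-\kappa}$. By (c) it has one multiplier of modulus greater than $1$ and one of modulus less than $1$. If its period were a proper divisor of $p$, we would have $F^n(z_0)=z_0$ for some $n\in[p/2,2p/3]$. This is impossible for large $p$, because (a) gives $\|F^n(z_0)\|\le Cp^{-\kappa}$, whereas $\|z_0\|\asymp(\log p)^{-\kappa}$.

(2) Take $N$ large and $p=(2L+2)N$. To $\alpha\in\{0,1\}^{\mathbb Z}$ we associate the itinerary
$$N_{2k}=(1+\alpha_k)N,\qquad N_{2k+1}=p-N_{2k}.$$
By (d), the map $\alpha\mapsto z_0$ is continuous and intertwines the shift with $F^p$. By (a), the norm of $F^{kp+N}(z_0)$ is comparable to $(\log N)^{-\kappa}$ if $\alpha_k=0$, and is at most $CN^{-\kappa}$ if $\alpha_k=1$. So for large $N$ the map is injective, and thus a homeomorphism onto a compact set $\Lambda$. By (c), (d) and the cone criterion (see [KH, Section 6.4]), $\Lambda$ is hyperbolic. Its orbit lies in a ball of radius $C(\log N)^{-\kappa}$, so it suffices to choose $N=\lceil\exp((2C/r)^\nu)\rceil$.

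(3) Take $N_k=N_*(2L)^{|k|}$. By (a) the orbit of $z_0$ converges to $O$ in both time directions. By (b) its direction converges in neither. ∎

## 4. Automorphisms and generic germs

It remains to show that splitting is the rule. We start with the global case.

**Proposition 4.1:** *Let $F$ be a holomorphic automorphism of $\mathbb C^2$ of the form (0.1). Then $F$ splits at $(e,\sigma)$ for every attracting vector $e$ with $\operatorname{Re}\gamma>0$ and for both signs $\sigma$.*

*Proof:* Parametrize the graph of $h^+$ by the Fatou coordinate $\tau$, and extend the parametrization to $\mathbb C$ by setting $\psi^+(\tau)=F^{-n}\bigl(\psi^+(\tau+n)\bigr)$ for large $n$. We get an injective holomorphic immersion $\psi^+\colon\mathbb C\to\mathbb C^2$. The same construction for $F^*$ gives $\psi^*$, and we put $\psi^-(\tau)=\omega\psi^*(-\tau)$. Then
$$F\bigl(\psi^\pm(\tau)\bigr)=\psi^\pm(\tau+1),$$
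and $\psi^\pm(\tau)\to O$ as $\tau\to\infty$ with $|\arg(\pm\tau)|<5\pi/8$.

Consider the space of all germs of smooth complex curves at points of $\mathbb C^2$. With its natural topology it is a one-dimensional complex manifold immersed in $\mathbb C^2$, and it is Hausdorff by the identity principle. The maps $\psi^\pm$ lift to open embeddings $\hat\psi^\pm$ of $\mathbb C$ into this space.

Suppose that $D\equiv0$. Then the images of $\hat\psi^+$ and $\hat\psi^-$ meet, so their union $X$ is a connected Riemann surface. It is not compact, because it is immersed in $\mathbb C^2$. It is not hyperbolic, because it contains a copy of $\mathbb C$. So its universal cover is $\mathbb C$. The lifts of $\hat\psi^\pm$ to the universal cover are injective entire functions, hence affine and surjective. It follows that both maps $\hat\psi^\pm\colon\mathbb C\to X$ are bijective.

Therefore $\psi^-=\psi^+\circ\ell$ for an affine map $\ell$. This map commutes with $\tau\mapsto\tau+1$, and so it is a translation. But then $\psi^+(\tau)\to O$ as $\tau\to\infty$ in all directions, and $\psi^+$ is constant by Liouville's theorem, a contradiction. ∎

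To pass to generic germs we shall use the following interpolation theorem (see [W] and [F]): *every finite jet at $O$ of a germ of biholomorphism of $(\mathbb C^2,O)$ is the jet of a holomorphic automorphism of $\mathbb C^2$.*

*Proof of Theorem 0.1:* By Corollary 3.3 it suffices to prove each assertion with "split" in place of "chaotic". Part (ii) is then Proposition 4.1.

(i) By the interpolation theorem, $\mathcal B_r^k(J)$ contains the restriction of an automorphism $F_0$. By Proposition 4.1, $F_0$ splits at $(e_0,1)$ and at $(e_1,-1)$. Let $\mathcal O\subset\mathcal B_r^k(J)$ be any open ball centered at $F_0$.

For $F\in\mathcal O$, both $F$ and $F^{-1}$ are defined on a fixed neighbourhood of the origin, and depend holomorphically on $F$. The bounds in (2.1), for $F$ and for $F^*$, are uniform on $\mathcal O$. So $R$ and $R_1$ can be chosen independently of $F$, and the fixed point in the proof of Lemma 2.1 depends holomorphically on $F$. Hence the splitting functions $D_F^0$ and $D_F^1$ at $(e_0,1)$ and $(e_1,-1)$ are defined on fixed sectors and are holomorphic in $F$.

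Choose points $t^0$ and $t^1$ with $D^j_{F_0}(t^j)\ne0$. The holomorphic function
$$F\mapsto D_F^0(t^0)\,D_F^1(t^1)$$
does not vanish identically on $\mathcal O$, and $F$ is split wherever it is non-zero. So the split germs contain an open dense subset of $\mathcal O$, and this subset contains $F_0$. As the radius of $\mathcal O$ is arbitrary, the first assertion follows.

The Taylor polynomials of $F_0$ converge to $F_0$ uniformly on $B_r$. So for large $d$ the space of polynomial maps in $\mathcal B_r^k(J)$ of degree at most $d$ contains a map $F_1$ splitting at $(e_0,1)$ and at $(e_1,-1)$. We repeat the argument in this finite-dimensional space, with $F_1$ in place of $F_0$. In every ball centered at $F_1$ the non-split maps lie in a proper analytic subset, and hence they have measure zero.

(iii) Let $\nu=1$, and suppose that $F$ is not split. Then for some $j$ it splits neither at $(e_j,1)$ nor at $(e_j,-1)$. Now $t=1/x$ is single-valued, and $\omega=-1$ for both signs. The functions $h^+$ on $S$ and $h^-$ on $-S$ agree on both components of $S\cap(-S)$. So they glue to a holomorphic function $h$ near $t=\infty$, vanishing at infinity. The map $x\mapsto xE_j\bigl(h(1/x)\bigr)$ parametrizes a smooth holomorphic curve through $O$. It contains the graph of $h^+$, and so it is invariant by the identity principle. ∎

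*Proof of Corollary 0.2:* Suppose that a chaotic germ $F$ is topologically conjugated to the time-1 map of a continuous local flow fixing $O$. Transporting the flow, we obtain a continuous family $(\Phi^s)_{0\le s\le1}$ with $\Phi^0=I$ and $\Phi^1=F$, commuting with $F$ on a neighbourhood $U$ of the origin independent of $s$. Take a saddle cycle of period $p>1$ in $U$, and a point $z$ in it. The path $s\mapsto\Phi^s(z)$ consists of fixed points of $F^p$. Since $z$ is an isolated fixed point of $F^p$, the path is constant. Thus $F(z)=z$, a contradiction. Together with Theorem 0.1.(i), this disproves the Conjecture.

Now let $F$ have admissible leading term, and take $k\ge\nu+1$. The time-1 map of the $k$-jet of the formal infinitesimal generator of $F$ has the same $k$-jet as $F$. By Theorem 0.1.(i), so does some chaotic germ. These two germs are not topologically conjugated, and so at least one of them is not topologically conjugated to $F$. ∎

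*Proof of Corollary 0.3:* The Jacobian of $F$ is identically $1$, so $P$ has zero divergence and $P=(H_w,-H_z)$ with $H$ homogeneous of degree $\nu+2$. By Euler's identity, the characteristic directions are the zeros of $H$. If these are simple, there are $\nu+2$ of them and they are non-degenerate. As $dP_e$ has zero trace, $\gamma-1=2\kappa$. So all the exponents equal $1+2\kappa>0$, and Theorem 0.1.(ii) applies. In the example, $H=(w^{\nu+2}-z^{\nu+2})/(\nu+2)$. ∎

**Remark 4.1:** Let $F$ be a chaotic germ with admissible leading term, and take its product with $n-2$ copies of $u\mapsto u+u^{\nu+1}$. The resulting germ of $\mathbb C^n$ has only non-degenerate characteristic directions, and has isolated cycles accumulating at the origin. By the proof of Corollary 0.2 it is not topologically conjugated to a time-1 map. So the non-degeneracy of all characteristic directions, suggested in [AT] as a possible genericity condition, is insufficient in every dimension $n\ge2$. We do not know whether generic germs have horseshoes when $n\ge3$.
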